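\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\thr}{\varsigma}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\trace}{trace}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
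\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp multipliers on compact Lie groups]
{Sharp multiplier theorems for sub-Laplacians on compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact semisimple Lie group of dimension $d$, let $K$ be a closed subgroup, and let $L$ be any left-invariant sub-Laplacian whose vector fields span the orthogonal complement of the Lie algebra of $K$. We attach to $(G,K)$ an integer $e\ge0$, computed from roots and weights, and prove a Mikhlin theorem for $L$ with smoothness $s>(d+e)/2$. The estimate is uniform under elliptic regularisation of $L$, and in this form $(d+e)/2$ is the exact threshold for every pair $(G,K)$. For $L$ itself, the threshold is half the topological dimension if and only if $e=0$. This is the case whenever $K$ is a torus, which gives sharp theorems on all compact semisimple groups. On $\mathrm{SU}(2l)$ with $K=\mathrm{Sp}(l)$, $l\ge2$, the threshold is exactly $d/2+l$.
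\end{abstract}
\maketitle

\section{Introduction}

This paper studies how much smoothness a function $F$ needs for $F(L)$ to be bounded on $L^p(G)$, where $L$ is a sub-Laplacian on a compact Lie group $G$. We treat all left-invariant sub-Laplacians whose horizontal distribution is that of a fibration $G\to G/K$, and we decide exactly when half the topological dimension is enough.

For general Fourier multipliers on $G$, Ruzhansky and Wirth \cite{RW} obtained a theorem of Mikhlin type with slightly more than $d/2$ difference conditions, $d=\dim G$; see Fischer \cite{F} for fractional conditions. Functions of a sub-Laplacian do not in general satisfy such elliptic conditions, and the subelliptic estimates of \cite{RW} come with a loss of derivatives. The general result for $F(L)$ is due to Alexopoulos \cite{A}. It asks for smoothness $s>Q/2$, where $Q>d$ is the local homogeneous dimension. Cowling and Sikora \cite{CS} showed that on $\mathrm{SU}(2)$ one can replace $Q/2=2$ by $d/2=3/2$. Their method uses explicit eigenfunction expansions, and it was extended to complex and quaternionic spheres in \cite{CKS,ACMM}. We know of no published sharp result for a non-elliptic sub-Laplacian on a compact simple group of higher rank.

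The same question has a longer history on stratified groups. There the condition $s>Q/2$ goes back to Christ \cite{C} and to Mauceri and Meda \cite{MaMe}. It was lowered to $s>d/2$ on groups of Heisenberg type by M\"uller and Stein \cite{MS} and Hebisch \cite{H}, on further classes of two-step groups by Martini and M\"uller \cite{MM14}, and recently on the Engel group by Han and Yang \cite{HY}. Martini, M\"uller and Nicolussi Golo \cite{MMN} proved that the threshold is never below $d/2$, and asked whether this necessary condition is also sufficient.

For the sub-Laplacians considered here the answer is governed by one integer. An element $\mu$ of the Lie algebra of $K$ annihilates a subspace of the horizontal space, and $K$ moves this subspace in the Grassmannian. Subtract the codimension of the subspace from the dimension of its orbit, and let $e$ be the largest value so obtained. In Theorem \ref{thm:1} we prove a multiplier theorem with $s>(d+e)/2$. It holds uniformly for the operators $L+\eps^2\Delta$, and $(d+e)/2$ is the exact threshold for this family. In Theorem \ref{thm:2} we show that the threshold of $L$ itself is $d/2$ if and only if $e=0$. In particular, this property depends on the distribution and not on the metric.

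Corollary \ref{cor:1} lists pairs with threshold $d/2$. Among them is the sub-Laplacian formed from the root vectors of an arbitrary compact semisimple group. Corollary \ref{cor:2} gives exact thresholds lying strictly between $d/2$ and $Q/2$.

The proof of the upper bound uses no eigenfunctions. Right-invariant derivatives are conserved by the wave equation of $L$. Comparing them with left-invariant derivatives confines a wave of given vertical frequency to a neighbourhood of a chain of submanifolds of $G/K$. This confinement in turn slows down its motion along the fibres. The comparison of left- and right-invariant fields goes back to the weighted Plancherel estimates of Hebisch and Zienkiewicz \cite{HZ} and Martini \cite{M12}. Our frequency decomposition is in the spirit of Seeger, Sogge and Stein \cite{SSS} and of the cap decomposition used by Niedorf \cite{N} on certain two-step groups. The lower bounds build on the stationary phase analysis of Mehler's formula by Martini and M\"uller \cite{MM16}.

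Section \ref{sec:results} contains the statements and examples. The multiplier estimate is proved in Section \ref{sec:proofs} and the lower bounds in Section \ref{sec:necessary}. In Section \ref{sec:appl} we compute $e$ for the pairs appearing in the corollaries.

\section{Multiplier theorems for sub-Laplacians}
\label{sec:results}

Let $G$ be a compact connected semisimple Lie group. We equip its Lie algebra $\g$ with the negative $\ip\cdot\cdot$ of the Killing form and write $\Delta$ for the corresponding positive Laplacian. Let $K$ be a nontrivial closed connected subgroup whose Lie algebra $\fk$ contains no nonzero ideal of $\g$, and put
$$
\fp=\fk^\perp,\qquad n=\dim\fp,\qquad m=\dim\fk,\qquad d=n+m,\qquad Q=n+2m .
$$
The assumption on $\fk$ says that it acts faithfully on $\fp$. Equivalently, $\fp+[\fp,\fp]=\g$, and this holds precisely when $\fp$ generates $\g$. For an arbitrary basis $X_1,\dots,X_n$ of $\fp$ we consider
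$$
L=-\sum_{j=1}^nX_j^2,\qquad L_\eps=L+\eps^2\Delta,\quad 0\le\eps\le1 .
$$

Fix a Cartan subalgebra $\ft$ of $\fk$, and let $r=\dim\ft$. A \emph{weight} means a weight of $\ft$ on $\fp_\C$ and a \emph{root} means a root of $\fk$; both are regarded as real linear forms on $\ft$. A \emph{flat} is an intersection of kernels of weights. Both $\ft$ and $\{0\}$ are flats. For a flat $\fa$ put
$$
\fp_\fa=\{x\in\fp:[\fa,x]=0\},\qquad
e(\fa)=\dim(K\cdot\fp_\fa)-\codim\fp_\fa ,
$$
where $K\cdot\fp_\fa$ is the orbit of $\fp_\fa$ in the Grassmannian of $\fp$ and the codimension is taken in $\fp$. Up to conjugacy, the $\fp_\fa$ are the kernels of the maps $\ad\mu|_\fp$, $\mu\in\fk$. We define
\begin{equation}\label{eq:e}
e=\max_\fa e(\fa),\qquad e_1=\max_{\dim\fa\le1}e(\fa).
\end{equation}
Since $e(\{0\})=0$, we have $0\le e_1\le e<m$.

Fix a nonzero $\psi_0\in C_c^\infty(0,\infty)$. For a bounded Borel function $F$ on $[0,\infty)$ let
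$$
\|F\|_{(s)}=\sup|F|+\sup_{t>0}\|\psi_0\,F(t\,\cdot)\|_{C^s},
$$
where $C^s$ is the H\"older space. We denote by $\thr(L)$ the infimum of those $s>0$ for which
\begin{equation}\label{eq:mikhlin}
\|F(L)\|_{L^p\to L^p}\le C_{p}\|F\|_{(s)}\qquad\text{for all $F$ and all $1<p<\infty$}.
\end{equation}
We denote by $\thr^*(L)$ the infimum of those $s$ for which \eqref{eq:mikhlin} holds for all $L_\eps$, with constants independent of $\eps$.

\begin{thm}\label{thm:1}
Let $s>(d+e)/2$ and $\|F\|_{(s)}<\infty$. Then $F(L_\eps)$ is of weak type $(1,1)$ and bounded on $L^p(G)$ for $1<p<\infty$, with bounds $C\|F\|_{(s)}$ independent of $\eps\in[0,1]$. Moreover,
$$
\thr^*(L)=\frac{d+e}2 .
$$
\end{thm}

\begin{thm}\label{thm:2}
We have $e_1\ge e/r$ and
$$
\frac{d+e_1}2\le\thr(L)\le\frac{d+e}2 .
$$
Consequently, $\thr(L)=d/2$ if and only if $e=0$. If $L$ is $\Ad(K)$-invariant, then also $\thr(L)\ge(d+e-r+1)/2$.
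\end{thm}

\begin{rem}
a) For each fixed $\eps>0$ the operator $L_\eps$ is elliptic and has threshold $d/2$, see \cite{SS}. Thus $e/2$ is the exact amount of additional smoothness needed for uniformity in $\eps$.
\\
b) If $e_1<e$, we do not determine the exact value of $\thr(L)$. For $\Ad(K)$-invariant operators Theorem \ref{thm:2} locates it within $(r-1)/2$.
\\
c) We measure smoothness in the H\"older scale, as in \cite{A} and in the lower bounds of \cite{MMN}. On $\mathrm{SU}(2)$ the theorem of \cite{CS} allows an $L^2$-Sobolev condition of the same order. We do not prove that refinement here.
\end{rem}

The following consequences are proved in Section \ref{sec:appl}. Their statements about exact thresholds hold for every choice of the basis of $\fp$.

\begin{cor}\label{cor:1}
If every root is proportional to a nonzero weight, then $\thr(L)=d/2$. This applies when $K$ is a torus, when $K$ has rank one, when $K$ is the diagonal in $G=K\times K$, and to $(G,K)=(\mathrm{SU}(l),\mathrm{SO}(l))$.
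\end{cor}

\begin{expl}
Let $K$ be a maximal torus of $G$, and let $X_\alpha,Y_\alpha$ span the real root plane of $\g$ belonging to $\alpha$. Then
$$
L=-\sum_{\alpha>0}(X_\alpha^2+Y_\alpha^2)
$$
has threshold $\frac12\dim G$. For $G=\mathrm{SU}(2)$ this is the operator of \cite{CS}.
\end{expl}

\begin{cor}\label{cor:2}
\begin{enumerate}
\item For $(G,K)=(\mathrm{SU}(2l),\mathrm{Sp}(l))$ with $l\ge2$, we have $\thr(L)=d/2+l$.
\item For $(G,K)=(\mathrm{SO}(l+1),\mathrm{SO}(l))$ with $l\ge2$, we have
$$e=\max_{0\le j\le l/2}2j(l-2j-1),$$
where $j$ is an integer. Hence $\thr(L)=d/2$ if and only if $l\le3$, and $\thr(L)=d/2+l-3$ for $3\le l\le7$. For $\Ad(K)$-invariant $L$ we have $\thr(L)=\frac38l^2+O(l)$.
\end{enumerate}
\end{cor}

For comparison, in (2) we have $d/2=l(l+1)/4$ and $Q/2=l^2/2$. On $\mathrm{SO}(5)$ the numbers $d/2$, $\thr(L)$ and $Q/2$ are $5$, $6$ and $8$.

\section{Proofs}
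\label{sec:proofs}

Here we prove the multiplier estimate in Theorem \ref{thm:1}. After some algebraic preparation we cut a mollifier into pieces according to the vertical frequency. We then find the region in which the wave issuing from each piece is concentrated, and apply the Cauchy--Schwarz inequality there.

Implicit constants may depend on $G$, $K$ and $L$, but never on $\eps$. For $Z\in\g$ we write $Z$ and $\widetilde Z$ for the associated left- and right-invariant vector fields, and $Z_\fk$, $Z_\fp$ for its components. Left-invariant operators act by convolution on the right.

\subsection{Subalgebras attached to a flat}
For a flat $\fa$ let
$$
\fh_\fa=\{\nu\in\fk:[\nu,\fp_\fa]=0\},\qquad
\fk_\fa=\{\nu\in\fk:[\nu,\fa]=0,\ \nu\perp\fa\}.
$$

\begin{lem}\label{lem:alg}
\begin{enumerate}
\item $\fa$ is a Cartan subalgebra of $\fh_\fa$. There is an orthogonal decomposition $\fk=\fh_\fa\oplus\fk_\fa\oplus\fq_\fa$, where $\fq_\fa$ is the sum of the root planes which centralise neither $\fa$ nor $\fp_\fa$. Moreover,
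$$e(\fa)=\dim\fq_\fa-\codim\fp_\fa.$$
\item The vectors $[x,y]_\fk$ with $x,y\in\fp_\fa$ span $\fk_\fa$.
\item $\fp_\fa\oplus\fk_\fa$ is the Lie algebra of a closed connected subgroup $G_\fa$ of $G$.
\item For $w_0$ in an open dense subset of $\fp_\fa\times\fk_\fa$, invariant under separate dilations of the two factors, the map
$$\fq_\fa\times(\fp_\fa\times\fk_\fa)\to\fp\times\fk,\qquad (Y,w)\mapsto\Ad(\exp Y)w,$$
is an immersion at $(0,w_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The subalgebra $\fh_\fa$ is $\ft$-invariant, so it is the sum of $\fh_\fa\cap\ft$ and some root planes. Since $\fa$ is a flat, $\fh_\fa\cap\ft=\fa$. If the plane of a root $\alpha$ lies in $\fh_\fa$, then its coroot lies in $\fa$, and so $\alpha|_\fa\ne0$. This gives the first two assertions. A root plane with $\alpha|_\fa\ne0$ maps $\fp_\fa$ into its orthogonal complement. Therefore the stabiliser of $\fp_\fa$ in $\fk$ is $\fh_\fa\oplus\fk_\fa$.

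(2) These vectors commute with $\fa$ and are orthogonal to it. An element of $\fk_\fa$ orthogonal to all of them annihilates $\fp_\fa$, and vanishes by (1).

(3) This space is the orthogonal complement of $\fa$ in the centraliser of $\fa$ in $\g$. It is the sum of the semisimple part of that centraliser and the orthogonal complement of $\fa$ in its centre. Both $\fa$ and this centre are Lie algebras of closed tori. The Killing form is, up to a factor, rational on the unit lattice of a maximal torus of $G$. Hence the complement is also the Lie algebra of a closed torus.

(4) For $w_0=(y,u)$ and $Y\in\fq_\fa$, the vector $([Y,y],[Y,u])$ is orthogonal to $\fp_\fa\times\fk_\fa$. We need it to vanish only for $Y=0$. This is a Zariski open condition, so one example suffices. Choose $u\in\ft\ominus\fa$ so that $\alpha(u)=0$ only if the coroot of $\alpha$ lies in $\fa$. Choose $y\in\fp_\fa$ not annihilated by any root plane of $\fq_\fa$. The solutions $Y$ form an $\fa$-submodule of the sum of the root planes with coroot in $\fa$. These planes are inequivalent irreducible $\fa$-modules, so the submodule is a sum of root planes. It is zero by the choice of $y$.
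\end{proof}

\subsection{Balls and a family of mollifiers}
Let $\nabla_\eps$ be the system consisting of the $X_j$ and of $\eps$ times an orthonormal basis of $\g$. Let $|g|_\eps$ be the associated control distance from the identity, and let $B_\eps(t)=\{|g|_\eps\le t\}$. The operator $\cos(t\sqrt{L_\eps})$ propagates supports by at most $|t|$ in this distance \cite{Me}. The symbol $\dist$ always refers to the Riemannian metric induced by $\ip\cdot\cdot$.

In the coordinates $g=\exp(x)\exp(u)$, $x\in\fp$, $u\in\fk$, an admissible path of unit speed satisfies $|\dot x|\lesssim1$ and $|\dot u|\lesssim|x|+\eps$. Together with the ball-box theorem for $L$, see \cite{NSW}, this shows that for small $t$ the ball $B_\eps(t)$ is comparable to $\{|x|\le t,\ |u|\le t(t+\eps)\}$. Thus $K\cap B_\eps(t)$ is comparable to the ball of radius $t(t+\eps)$ in $K$, and
\begin{equation}\label{eq:balls}
|B_\eps(t)|\approx t^n\big(t(t+\eps)\big)^m,\qquad 0<t\le1 .
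\end{equation}
In particular, the balls are uniformly doubling.

Fix an even Schwartz function $\chi$ without zeros in $[-2,2]$ and with $\supp\widehat\chi\subset[-1,1]$. For $\lambda\ge1$ let $\kappa_0$ and $\kappa_1$ be the convolution kernels of the commuting operators $\chi(\sqrt L/\lambda)$ and $\chi(\eps\sqrt\Delta/\lambda)$. Put
$$
\kappa=\kappa_0*\kappa_0*\kappa_0*\kappa_1,\qquad \Lambda=\frac{\lambda}{\eps+\lambda^{-1}},\qquad V=\lambda^{-n}\Lambda^{-m}\approx|B_\eps(1/\lambda)| .
$$
Finite propagation and the estimates for derivatives of the heat kernel \cite{VSC} give
\begin{equation}\label{eq:kappa0}
|X^I\kappa_0|+|\widetilde X^I\kappa_0|\lesssim\lambda^{Q+|I|}\,1_{B_0(1/\lambda)}
\end{equation}
for every word $X^I$ in the $X_j$. For $\eps>0$ the central function $\kappa_1$ is supported in the Riemannian ball of radius $\eps/\lambda$, and its derivatives of order $N$ are $O((\lambda/\eps)^{d+N})$. It follows that, for words in unit vectors of $\fk$,
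\begin{equation}\label{eq:kappa}
|\widetilde Y^I\kappa|\lesssim\Lambda^{|I|}V^{-1}\,1_{B_\eps(4/\lambda)} .
\end{equation}
Indeed, if $\eps\le1/\lambda$, we use $\fk\subset\fp+[\fp,\fp]$ and \eqref{eq:kappa0}. If $\eps>1/\lambda$, we differentiate $\kappa_1$ and note that a Riemannian ball of radius $\eps/\lambda$ meets $B_0(1/\lambda)$ in a set of measure $\lesssim(\eps/\lambda)^n\lambda^{-2m}$.

Our main estimate is the following.

\begin{prop}\label{prop:main}
Let $\lambda,T\ge1$, and let $F\in L^2(\R)$ be even with $\supp\widehat F\subset[-T,T]$. Then for every $s>(d+e)/2$,
$$
\|F(\sqrt{L_\eps}/\lambda)\kappa\|_1\le C_s\,T^{s}\,(\|F\|_\infty+\|F\|_2).
$$
\end{prop}

For its proof we fix a small $\delta>0$, on which constants may depend, and we may assume that $T$ is large. We set
$$
S=T^\delta,\qquad t=T/\lambda,\qquad \tau=\min(1,t+\eps),\qquad \beta=S^2\lambda/\tau .
$$
These parameters satisfy
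\begin{equation}\label{eq:param}
\Lambda\le\lambda^2,\qquad \beta\ge S^2\lambda,\qquad \frac12\le\frac{S^2\Lambda}{\beta}=\frac{\tau}{\eps+\lambda^{-1}}\le T .
\end{equation}
We write $a\lessapprox b$ if $a\lesssim S^Cb$ with $C$ depending only on $d$. A function is \emph{negligible} if it is supported in $B_\eps(Ct)$ and has $L^2$ norm $O(T^{-N}V^{-1/2})$ for every $N$. By doubling, its $L^1$ norm is then $O(T^{-N})$ for every $N$.

\subsection{Decomposition of the vertical frequency}
For $\mu\in\fk$ define a norm on $\fk$ by
$$
\|\nu\|_\mu=\sup_{0\ne x\in\fp}\frac{|[\nu,x]|}{\beta|x|+|[\mu,x]|},
$$
and let $U_\mu$ be its unit ball. It contains a Euclidean ball of radius $c\beta$ and lies in one of radius $C(\beta+|\mu|)$. If $\|\mu'-\mu\|_\mu\le\frac12$, the norms at $\mu$ and $\mu'$ differ by at most a factor $2$. So $S\|\cdot\|_\mu$ is a slowly varying metric. By \cite[Section 1.4]{Ho}, $\fk$ is covered with bounded overlap by \emph{boxes} $\Box=\mu_\Box+S^{-1}U_{\mu_\Box}$, and there is a subordinate partition of unity whose derivatives are uniformly bounded on the scale of each box.

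Multiply this partition by $\theta(\cdot/(S^2\Lambda))$, where $\theta\in C_c^\infty(\fk)$ is supported in the unit ball and equals $1$ near $0$. Call the nonzero products $\theta_\Box$. There are $O((ST)^m)$ of them, and $|\mu|\lesssim S^2\Lambda$ on the corresponding boxes. Let $\phi_\Box$ be the function on $K$ determined by
$$
\int_Kf\phi_\Box=\int_\fk f(\exp Z)\,\theta(\beta Z/S)\,\check\theta_\Box(Z)\dd Z,
$$
where $\check\theta_\Box$ is the Euclidean inverse Fourier transform. We regard $\phi_\Box$ as a measure on $G$. It is supported in $B_\eps(Ct)$, because $S/\beta\le t(t+\eps)$.

The function $\sum\check\theta_\Box$ is a Schwartz function at scale $(S^2\Lambda)^{-1}$, with integral $1$ and vanishing higher moments. It is truncated at a radius which is larger by a factor $\gtrsim S$. Taylor's formula and \eqref{eq:kappa} therefore show that
\begin{equation}\label{eq:decomp}
\kappa-\sum_\Box\phi_\Box*\kappa\quad\text{is negligible.}
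\end{equation}

Now fix a box and an \emph{arbitrary} point $\mu$ in it. Put
$$
v(\sigma)=\cos(\sigma\sqrt{L_\eps})(\phi_\Box*\kappa),\qquad \mathcal E=\lambda^n|U_\mu|\lessapprox V^{-1}.
$$
For $|\sigma|\le t$ the function $v(\sigma)$ is supported in $B_\eps(C_0t)$, with a fixed $C_0$. Let
$$
P=\{Y\in\fk:|\ip\nu Y|\le S\text{ for all }\nu\in U_\mu\},
$$
and choose a basis $Y_1,\dots,Y_m\in P$ in which all points of $P$ have bounded coordinates. Let $\mathcal D$ be the family of operators
$$
\lambda^{-1}X_j,\qquad\lambda^{-1}\widetilde X_j,\qquad\widetilde Y_l-\ii\ip\mu{Y_l}.
$$

\begin{lem}\label{lem:L2}
We have $\|v(0)\|_2^2\lesssim\mathcal E$. For all $\sigma$, all $N\ge0$ and all $D_1,\dots,D_N\in\mathcal D$,
$$
\|\nabla_\eps v(\sigma)\|_2^2+\|D_1\cdots D_N\partial_\sigma v(\sigma)\|_2^2\le C_N\lambda^2\mathcal E .
$$
\end{lem}

\begin{proof}
Right-invariant fields commute with all left-invariant operators. By \eqref{eq:kappa0}, one factor $\chi(\sqrt L/\lambda)$ absorbs any word in the $\lambda^{-1}X_j$. By the joint spectral theorem, the factor $\chi(\sqrt L/\lambda)\chi(\eps\sqrt\Delta/\lambda)$ absorbs $\sqrt{L_\eps}/\lambda$. It remains to bound $\|D_1\cdots D_N(\phi_\Box*\kappa_0)\|_2^2$ by $C_N\mathcal E$ when all the $D_i$ are right-invariant.

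Call a function on $K$ \emph{adapted} if in exponential coordinates it equals
$$|P|^{-1}\ee^{\ii\ip\mu Z}a(Z),$$
where $a$ is supported in $|Z|\le S/\beta$ and has bounded Schwartz seminorms in the coordinates given by the $Y_l$. The function $\phi_\Box$ is adapted. Since
$$
\{|Y|\le c/(S\Lambda)\}\subset P\subset\{|Y|\le CS/\beta\},
$$
multiplication by a fixed smooth function preserves adaptedness.

In exponential coordinates $\widetilde Y_l$ is differentiation along $Y_l+R(Z)Y_l$, where $R$ is smooth and $R(0)=0$. On the support, $R(Z)Y_l$ and its derivatives along $P$ have length $\lesssim S^2/\beta^2\le(S^2\Lambda)^{-1}$. Such vectors lie in $CP$ and have bounded inner product with $\mu$. Hence $\widetilde Y_l-\ii\ip\mu{Y_l}$ preserves adaptedness. Finally, for $X\in\fp$,
$$
\widetilde X(\phi*f)=\sum_j(c_j\phi)*\widetilde X_jf,\qquad\text{where }\Ad(k^{-1})X=\sum_jc_j(k)X_j .
$$

Thus $D_1\cdots D_N(\phi_\Box*\kappa_0)$ is a finite sum of terms $\phi*f$ with $\phi$ adapted and $f=\lambda^{-|I|}\widetilde X^I\kappa_0$. By the Cauchy--Schwarz inequality and \eqref{eq:kappa0},
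$$
\|\phi*f\|_2^2\le\|\phi\|_{L^2(K)}^2\,\|f\|_1\,\sup_g\int_K|f(kg)|\dd k\lesssim|P|^{-1}\lambda^{Q-2m}\lesssim\mathcal E .\qedhere
$$
\end{proof}

\subsection{The flag of a frequency}
We may suppose that $\mu\in\ft$. In general one conjugates all the objects below by an element of $K$, which does not affect the constants.

Put $\fa_0=\ft$. For $i=1,\dots,r$ choose, among the weights not vanishing on $\fa_{i-1}$, a weight $\gamma_i$ for which $|\gamma_i(\mu)|$ is smallest. Set
$$
\fa_i=\fa_{i-1}\cap\ker\gamma_i,\qquad\beta_0=\beta,\qquad\beta_i=\beta+|\gamma_i(\mu)|,\qquad R_i=\beta_i/\beta .
$$
Then $\fa_r=\{0\}$ and $1=R_0\le\dots\le R_r\lesssim T$. Only finitely many flags $(\fa_i)$ occur. A weight or root which vanishes on $\fa_i$ is a combination of $\gamma_1,\dots,\gamma_i$, so its value at $\mu$ is $O(\beta_i)$.

Write $\fp_i,\fk_i,\fh_i,G_i,e^{(i)}$ for the objects attached to $\fa_i$, and let $n_i,m_i,h_i$ be the dimensions of the first three. The $\fp_i$, $\fk_i$ and $G_i$ increase with $i$, while the $\fh_i$ decrease. Put $\fp_{-1}=\{0\}$ and $\fh_{-1}=\fk$. If $x_i$ is the component of $x\in\fp$ in $\fp_i\ominus\fp_{i-1}$, then
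\begin{equation}\label{eq:mux}
\beta|x|+|[\mu,x]|\approx\sum_{i=0}^r\beta_i|x_i| .
\end{equation}
The norm of $\ad\nu|_{\fp_i}$ is comparable to $\dist(\nu,\fh_i)$. Consequently, if $\nu_i$ is the component of $\nu$ in $\fh_{i-1}\ominus\fh_i$, then
\begin{equation}\label{eq:U}
\|\nu\|_\mu\approx\max_{0\le i\le r}\frac{|\nu_i|}{\beta_i},\qquad |U_\mu|\approx\beta^m\prod_{i=1}^rR_i^{h_{i-1}-h_i}.
\end{equation}

Let $M=G/K$ with origin $o$. Put $K_i=G_i\cap K$, $M_i=G_io$ and $d_i(g)=\dist(go,M_i)$. The geodesics through $o$ in the compact normal homogeneous space $M_i$ are orbits of one-parameter groups with generator in $\fp_i$. Hence $M_i=\exp(\fp_i)o$, and the Killing field of any $\nu\in\fh_i$ vanishes on $M_i$. The length of the Killing field of $\nu$ at $go$ is
$$|\nu|_g:=|(\Ad(g^{-1})\nu)_\fp|.$$
We obtain
\begin{equation}\label{eq:killing}
|\nu|_g\lesssim|\nu|\,d_i(g)\quad(\nu\in\fh_i),\qquad|\nu|_g\lesssim|\nu|\dist(go,o)\quad(\nu\in\fk).
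\end{equation}

We also need coordinates along the fibres. By the tubular neighbourhood theorem, every $g$ with $d_i(g)$ small can be written as
\begin{equation}\label{eq:tube}
g=g_0\exp(x)k,\qquad g_0\in G_i,\quad x\in\fp\ominus\fp_i,\quad|x|=d_i(g),\quad k\in K .
\end{equation}
The coset $K_ik$ is uniquely determined by $g$ and depends smoothly on it. At points with $x=0$ the derivative of this coset along any $X\in\fp$ vanishes. Indeed, the coset is constant along $g_0k\exp(\sigma X)$ if $\Ad(k)X$ lies in $\fp_i$ or in $\fp\ominus\fp_i$. Therefore the Lipschitz function $w_i(g)=\dist(k,K_i)$ satisfies
\begin{equation}\label{eq:w}
|\nabla_\eps w_i|\lesssim d_i+\eps .
\end{equation}

\subsection{Concentration of waves}

\begin{lem}\label{lem:conc}
There is a set $\Omega\subset G$ such that $v(\sigma)1_{G\setminus\Omega}$ is negligible, uniformly for $|\sigma|\le t$, and
\begin{equation}\label{eq:Omega}
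|\Omega|\lessapprox t^n(t\tau)^m\prod_{i=1}^rR_i^{-(n_i-n_{i-1})-(m_i-m_{i-1})}.
\end{equation}
\end{lem}

\begin{proof}
If $\beta_{i+1}\le S^2\beta_i$ for all $i$, then $R_r\lessapprox1$ and we take $\Omega=B_\eps(C_0t)$. Otherwise let $j$ be the least index with $\beta_{j+1}>S^2\beta_j$, so that $R_j\lessapprox1$. In this case $t\ge\eps$, since $t<\eps$ would give $R_r\lesssim1$ by \eqref{eq:param}. Hence $\tau\le2t$. Define
$$
\Theta=\sum_{i>j}\beta_id_{i-1},\qquad A=S\beta_j\tau,\qquad\ell_i=3A/\beta_i\quad(i>j).
$$
We have $A\ge S^3\lambda$ and $\beta_r\lesssim S^2\Lambda$. Therefore
\begin{equation}\label{eq:ell}
\eps+\lambda^{-1}\lesssim\ell_i\le3/S,\qquad\ell_i\lessapprox\tau/R_i,\qquad|\nabla_\eps\Theta|\lesssim\lambda A/S .
\end{equation}
On $\{\Theta\le3A\}$ we have $d_i\le\ell_{i+1}$ for $j\le i<r$, so \eqref{eq:tube} is available there.

\emph{Step 1: a forbidden region.} Let $\Sigma=B_\eps(C_0t)\cap\{A\le\Theta\le2A\}$ and $g\in\Sigma$. Since $\dist(go,o)\lesssim\tau$, we get from \eqref{eq:U} and \eqref{eq:killing} that
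\begin{equation}\label{eq:upper}
|\nu|_g\lesssim\beta_j\tau+\Theta(g)\lesssim A,\qquad\nu\in U_\mu .
\end{equation}
We claim that $|\mu|_g\gtrsim A$. Split $\mu=\mu'+\mu''$ with $\mu''\in\fa_j$ and $|\mu'|\lesssim\beta_j$. Then $|\mu'|_g\lesssim A/S$. Write $g$ as in \eqref{eq:tube} with $i=j$. The group $G_j$ centralises $\mu''$, and
$$
\ee^{-\ad x}\mu''=\mu''+[\mu'',x]+O\big(|x|\,|[\mu'',x]|\big).
$$
So \eqref{eq:mux} and the gap at $j$ give
$$|\mu''|_g\approx|[\mu'',x]|\approx\sum_{i>j}\beta_i|x_i|.$$
For $i>j$ the group $G_j$ preserves $M_{i-1}$, and so $d_{i-1}(g)\lesssim\sum_{l\ge i}|x_l|$. Hence $|\mu''|_g\gtrsim\Theta(g)\ge A$, which proves the claim.

Choose a unit vector $X\in\fp$ with $\ip\mu{\Ad(g)X}=|\mu|_g$. Put $Y=(\Ad(g)X)_\fk$ and $X'=(\Ad(g)X)_\fp$. For every smooth $f$ we have, at the point $g$,
$$
\ii|\mu|_g\,f=Xf-\widetilde{X'}f-(\widetilde Y-\ii\ip\mu Y)f .
$$
By \eqref{eq:upper}, $Y\in C(A/S)P$. It follows that
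$$
|f|\lesssim S^{-1}\sum_{D\in\mathcal D}|Df|\qquad\text{on }\Sigma .
$$
Since $f$ is arbitrary, this pointwise inequality can be iterated. With Lemma \ref{lem:L2} it gives, for every $N$,
\begin{equation}\label{eq:barrier}
\|\partial_\sigma v(\sigma)\|_{L^2(\Sigma)}^2\lesssim T^{-N}\lambda^2\mathcal E .
\end{equation}

\emph{Step 2: confinement in the base.} Let $I=|\partial_\sigma v|^2+|\nabla_\eps v|^2$. For a Lipschitz weight $W(\sigma,g)$ the wave equation implies
\begin{equation}\label{eq:energy}
\frac{\mathrm d}{\mathrm d\sigma}\int_GWI\le\int_G(\partial_\sigma W)\,I+2\int_G|\nabla_\eps W|\,|\partial_\sigma v|\,|\nabla_\eps v| .
\end{equation}
Let $\psi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Every point of $\supp v(0)$ is joined by an admissible path of length $O(1/\lambda)$ to some $k\in K$ with $\dist(k,1)\le S/\beta$. Along such a path $\Theta\lesssim A/S$, by \eqref{eq:ell}. So the weight $W=\psi(\Theta/A)$ vanishes on $\supp v(0)$. Now \eqref{eq:energy}, \eqref{eq:barrier} and Lemma \ref{lem:L2} give, for every $N$,
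\begin{equation}\label{eq:base}
\int_{\Theta\ge2A}I\lesssim T^{-N}\lambda^2\mathcal E,\qquad0\le\sigma\le t .
\end{equation}

\emph{Step 3: confinement in the fibres.} Let $j\le i<r$. By \eqref{eq:w} and \eqref{eq:ell} we have $|\nabla_\eps w_i|\le C_1\ell_{i+1}$ on $\{\Theta\le3A\}$. Also $S/\beta\le(t+\eps)/\lambda\lesssim t\ell_{i+1}$. After enlarging $C_1$ we therefore have $w_i\le C_1t\ell_{i+1}$ on $\supp v(0)$. Apply \eqref{eq:energy} to
$$
W=\psi\Big(\frac{w_i}{C_1t\ell_{i+1}}-\frac\sigma t\Big)\Big(1-\psi\Big(\frac\Theta A-1\Big)\Big).
$$
The two terms in which the first factor is differentiated have a nonpositive sum. The derivative of the second factor is supported in $\{\Theta\ge2A\}$, where \eqref{eq:base} applies. So the bound \eqref{eq:base} also holds for the integral over $\{\Theta\le2A,\ w_i\ge3C_1t\ell_{i+1}\}$.

Define
$$
\Omega=\{g\in B_\eps(C_0t):\ d_i(g)\le\ell_{i+1},\ w_i(g)\le3C_1t\ell_{i+1}\ \text{ for }j\le i<r\}.
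$$
We have shown that $\|\partial_\sigma v\|^2_{L^2(G\setminus\Omega)}\lesssim T^{-N}\lambda^2\mathcal E$. As $v(0)$ vanishes outside $\Omega$, integration in $\sigma$ proves the first assertion.

\emph{Step 4: the volume.} Use finitely many charts which flatten the nested compact submanifolds $M_i$. They show that the projection of $\Omega$ to $M$ has measure
$$\lesssim t^{n_j}\prod_{i>j}\ell_i^{\,n_i-n_{i-1}}.$$
Suppose that $g$ and $gk$ both lie in $\Omega$, with $k\in K$. Then $k\in B_\eps(2C_0t)$, so $\dist(k,1)\lesssim t\tau$. Moreover,
$$\dist(k,K_i)\le w_i(g)+w_i(gk)\lesssim t\ell_{i+1}.$$
The same argument for the nested subgroups $K_i$ shows that each fibre of $\Omega$ has measure
$$\lesssim(t\tau)^{m_j}\prod_{i>j}(t\ell_i)^{m_i-m_{i-1}}.$$
Now \eqref{eq:Omega} follows from \eqref{eq:ell}, $\tau\le2t$ and $R_j\lessapprox1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
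Normalise $\|F\|_\infty+\|F\|_2=1$, so that $\|\widehat F\|_1\lesssim T^{1/2}$. We have
$$
F(\sqrt{L_\eps}/\lambda)(\phi_\Box*\kappa)=\frac1{2\pi}\int_{-T}^T\widehat F(\sigma)\,v(\sigma/\lambda)\dd\sigma .
$$
This function is negligible outside $\Omega$, and by the spectral theorem its $L^2$ norm is $O(\mathcal E^{1/2})$. If $\omega(\mu)$ denotes the right-hand side of \eqref{eq:Omega}, its $L^1$ norm is therefore
$$\lessapprox(\omega(\mu)\lambda^n|U_\mu|)^{1/2}+T^{-N}.$$
This holds for every $\mu\in\Box$, so we may average over the box. Summing over the boxes and using \eqref{eq:decomp}, we get
\begin{equation}\label{eq:sum}
\|F(\sqrt{L_\eps}/\lambda)\kappa\|_1\lessapprox1+\int_{|\mu|\lesssim S^2\Lambda}\Big(\frac{\lambda^n\omega(\mu)}{|U_\mu|}\Big)^{1/2}\dd\mu .
\end{equation}

Split the domain into $O((\log T)^r)$ sets, according to the weights $\gamma_i$ and the dyadic sizes of the $R_i$ of the dominant conjugate of $\mu$. The number $m_i$ equals $i$ plus the number of roots vanishing on $\fa_i$. By the Weyl integration formula for $\fk$, each set thus has measure
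$$\lesssim\beta^m\prod_{i=1}^rR_i^{m_i-m_{i-1}}.$$
By \eqref{eq:U}, the square of its contribution to \eqref{eq:sum} is at most a constant times
$$
(t\lambda)^n(t\tau\beta)^m\prod_{i=1}^rR_i^{(m_i-m_{i-1})-(n_i-n_{i-1})-(h_{i-1}-h_i)} .
$$
Lemma \ref{lem:alg}(1) gives $e^{(i)}=m-m_i-h_i-n+n_i$. So the exponent of $R_i$ is $e^{(i-1)}-e^{(i)}$. As $e^{(r)}=0$, $R_0=1$ and $t\tau\beta=S^2T$, the last expression equals
$$
S^{2m}T^d\prod_{i=1}^r\Big(\frac{R_i}{R_{i-1}}\Big)^{e^{(i-1)}}\le S^{2m}T^dR_r^{\,e}\lessapprox T^{d+e}.
$$
Taking $\delta$ small enough proves the proposition.\qed

\subsection{Proof of the estimate in Theorem \ref{thm:1}}
The substitution $\xi\mapsto\xi^2$ preserves the condition on $F$, so we consider $F(\sqrt{L_\eps})$ with $\|F\|_{(s)}=1$. Write
$$F=F_0+\sum_{\lambda}F_\lambda(\cdot/\lambda),$$
where $\lambda\ge1$ is dyadic, $F_0$ is supported in $[0,2]$, and the $F_\lambda$ are even, supported in $[-2,2]$ and bounded in $C^s$. Since $L_\eps\ge L$, the number of eigenvalues of $\sqrt{L_\eps}$ in $[0,2]$ is bounded. Hence the kernel of $F_0(\sqrt{L_\eps})$ is bounded in $L^2$, and so in $L^1$.

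Let $k_\lambda$ be the kernel of $F_\lambda(\sqrt{L_\eps}/\lambda)$. Decompose $F_\lambda=\sum_TF_{\lambda,T}$ over dyadic $T\ge1$, with
$$\supp\widehat F_{\lambda,T}\subset[-T,T],\qquad\|F_{\lambda,T}\|_\infty+\|F_{\lambda,T}\|_2\lesssim T^{-s}.$$
Choose an even $\chi_*\in C_c^\infty(\R)$ with $\chi_*\chi=1$ on $[-2,2]$, and define $\kappa_*$ like $\kappa$ with $\chi_*$ in place of $\chi$. Then
$$
k_\lambda=\sum_T\big(F_{\lambda,T}(\sqrt{L_\eps}/\lambda)\kappa\big)*\kappa_*,\qquad k_\lambda=\kappa*\kappa_**k_\lambda .
$$
The standard kernel estimates for smooth functions of $L$ and of $\Delta$, see \cite{A}, give $\int|\kappa_*|(1+\lambda|g|_\eps)\dd g\lesssim1$. The function $F_{\lambda,T}(\sqrt{L_\eps}/\lambda)\kappa$ is supported in $B_\eps(5T/\lambda)$. For small $a>0$, Proposition \ref{prop:main} and the two identities above therefore yield
$$
\int_G|k_\lambda|\,(1+\lambda|g|_\eps)^a\dd g\lesssim1,\qquad\|\widetilde\nabla_\eps k_\lambda\|_1\lesssim\lambda .
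$$
Hence
$$
\sum_\lambda\int_{|g|_\eps\ge2|y|_\eps}|k_\lambda(y^{-1}g)-k_\lambda(g)|\dd g\lesssim\sum_\lambda\min\big(\lambda|y|_\eps,(\lambda|y|_\eps)^{-a}\big)\lesssim1 .
$$
The Calder\'on--Zygmund theorem on spaces of homogeneous type \cite{CW} now gives the weak type $(1,1)$, uniformly in $\eps$ by \eqref{eq:balls}. Interpolation and duality give the $L^p$ bounds.\qed

\section{Necessary conditions}
\label{sec:necessary}

\subsection{Contraction to a two-step group}
Let $\mathcal N=\fp\times\fk$ with the product
$$(x,u)(x',u')=(x+x',u+u'+\tfrac12[x,x']_\fk).$$
Let $\mathcal L$ be the sub-Laplacian on $\mathcal N$ defined by the $X_j$, and let $\Delta_u$ be the positive Laplacian in $u$. For $\iota\in\{0,1\}$ put $\mathcal L_\iota=\mathcal L+\iota\Delta_u$.

In the coordinates $g=\exp(\rho x+\rho^2u)$, the coefficients of $\rho^2L_{\iota\rho}$ converge to those of $\mathcal L_\iota$ as $\rho\to0$. Since $C_c^\infty(\mathcal N)$ is a core for $\mathcal L_\iota$, the resolvents converge strongly. This gives the usual transplantation inequality \cite{KST,M17}:
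\begin{equation}\label{eq:transplant}
\|F(\mathcal L_\iota)\|_{L^p\to L^p}\le\liminf_{\rho\to0}\|F(\rho^2L_{\iota\rho})\|_{L^p\to L^p},\qquad F\in C_0([0,\infty)).
\end{equation}

Give $\fp$ the inner product $(\cdot,\cdot)$ for which the $X_j$ are orthonormal. In this section, orthogonality in $\fp$ refers to this inner product. Define $J_\mu$ by $(J_\mu x,y)=\ip\mu{[x,y]}$. The kernel of $J_\mu$ is that of $\ad\mu|_\fp$. The Fourier transform $f\mapsto f^\mu$ in $u$ turns $\mathcal L$ into a twisted Laplacian $\mathcal L^\mu$. Its heat kernel is given by Mehler's formula
\begin{equation}\label{eq:mehler}
(4\pi z)^{-n/2}{\det}^{1/2}\Big(\frac{z|J_\mu|}{\sinh z|J_\mu|}\Big)\exp\Big(-\tfrac14\big(|J_\mu|\coth(z|J_\mu|)x,x\big)\Big),\qquad\operatorname{Re}z>0 .
\end{equation}

Fix a nonzero flat $\fa$ and abbreviate $\fh=\fh_\fa$, $\fq=\fq_\fa$. Let $\eta_0\in\fh$ satisfy $\ker J_{\eta_0}=\fp_\fa$. For $\mu\in\fk$ near $\eta_0$, let $P_\mu$ be the spectral projection of $J_\mu$ belonging to the eigenvalues near $0$. It is smooth in $\mu$, and for $\mu\in\fh$ it is the projection onto $\fp_\fa$.

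The operator $\mathcal L^\mu$ is the sum of twisted Laplacians on the ranges of $P_\mu$ and $1-P_\mu$. In the Schr\"odinger representation the second of these is a harmonic oscillator $H_\mu$, whose coefficients can be chosen to depend smoothly on $\mu$. Its eigenvalues are $\sum_j(2l_j+1)b_j(\mu)$, where the $l_j\ge0$ are integers and $\pm\ii b_j(\mu)$, $b_j>0$, are the remaining eigenvalues of $J_\mu$.

By a \emph{level} we mean a smooth function $E_0$, defined near $\eta_0$ in $\fh$, such that $E_0(\eta)$ is the only eigenvalue of $H_\eta$ in a fixed neighbourhood of $E_0(\eta_0)$. The lowest eigenvalue $\frac12\trace|J_\eta|$ is simple, so it is always a level.

\subsection{A lower bound attached to a level}

\begin{prop}\label{prop:lower}
Let $E_0$ be the lowest level or, if $L$ is $\Ad(K)$-invariant, any level. Put $E(\eta)=E_0(\eta)+\iota|\eta|^2$, and let $\varrho$ be the rank of $\nabla^2E+\nabla E\otimes\nabla E$ at $\eta_0$. If \eqref{eq:mikhlin} holds for $\mathcal L_\iota$ and all $F\in C_0([0,\infty))$, then
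$$
2s\ge d+e(\fa)-\dim\fh+\varrho .
$$
\end{prop}

\begin{proof}
Write $n'=\dim\fp_\fa$, $m'=\dim\fk_\fa$, $h=\dim\fh$ and $q=\dim\fq$, so that $m=h+m'+q$.

\emph{Step 1: the phase.} For $\nu\in\fk$ let $J'_\nu$ be the compression of $J_\nu$ to $\fp_\fa$. By Lemma \ref{lem:alg}(2), it depends only on the component $\nu'$ of $\nu$ in $\fk_\fa$, and the maps $J'_{\nu'}$ define a two-step stratified algebra $\fp_\fa\oplus\fk_\fa$. For $y\in\fp_\fa$, small $\nu'$, and $\sigma$ near $1$, put
$$
\varphi(\sigma,\nu',y)=\tfrac14\big(|J'_{\nu'}|\cot(\sigma|J'_{\nu'}|)y,y\big).
$$
We use the following fact from \cite{MM16}: for every two-step stratified algebra, the analytic function $\det\nabla^2_{\nu'}\varphi(1,\nu',y)$ is not identically zero.

Where it is nonzero, the map $(y,\nu')\mapsto(y,-\nabla_{\nu'}\varphi)$ is open. So we can choose a point $(y_0,\nu_0')$ with nonzero determinant whose image $w_0$ is as in Lemma \ref{lem:alg}(4). Since $\varphi$ is quadratic in $y$, we may rescale $y_0$ to be as small as we wish. Define
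$$
\Phi(\sigma,\eta,\nu',y)=\tfrac12(\sigma-\sigma_0)^2-\sigma E(\eta)+\varphi(\sigma,\nu',y),
$$
with $\sigma_0$ chosen so that $\partial_\sigma\Phi=0$ at $(1,\eta_0,\nu'_0,y_0)$. At this point the Hessian of $\Phi$ in $(\sigma,\eta,\nu')$ is
$$
\begin{pmatrix}1+O(|y_0|^2)&-\nabla E&O(|y_0|^2)\\-\nabla E&-\nabla^2E&0\\O(|y_0|^2)&0&\nabla^2_{\nu'}\varphi\end{pmatrix}.
$$
Eliminating the last block changes the top left entry by $O(|y_0|^2)$. For small $y_0$ we thus have $\partial_\sigma^2\Phi\ne0$, and the Hessian has rank at least $1+\varrho+m'$.

\emph{Step 2: the multiplier.} Let $\zeta$ be a bump function with small support and $\zeta(1)=1$. For large $T$ put
$$
F_T(\xi)=T^{1/2}\int\zeta(\sigma)\,\ee^{\ii T(\sigma-\sigma_0)^2/2}\,\ee^{-(1+\ii T\sigma)\xi}\dd\sigma .
$$
Then $|F_T^{(N)}(\xi)|\lesssim T^N\ee^{-\xi}$, and hence $\|\ee^{\xi/2}F_T\|_{(s)}\lesssim T^s$. We apply this multiplier to the heat kernel at time $\frac12$. It follows that the convolution kernel $\mathcal K$ of $F_T(\mathcal L_\iota)$ satisfies
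\begin{equation}\label{eq:Kp}
\|\mathcal K\|_p\le C_pT^s,\qquad1<p<\infty .
\end{equation}

\emph{Step 3: a test function.} Write
$$\mu=\eta+(\nu'+\nu'')/T,\qquad x=Ty+x',$$
with $\eta\in\fh$, $\nu'\in\fk_\fa$, $\nu''\in\fq$, $y\in\fp_\fa$ and $x'\perp\fp_\fa$. Let $\Pi_\mu$ be the finite rank spectral projection of $H_\mu$ belonging to the eigenvalues near $E_0(\eta_0)$. Let $\mathcal K^\mu_\Pi$ be the corresponding part of $\mathcal K^\mu$. For fixed $\mu$ and $P_\mu x$, it is orthogonal to $\mathcal K^\mu-\mathcal K^\mu_\Pi$ as a function of $(1-P_\mu)x$. Define $\Psi$ by
$$
\Psi^\mu(x)=\zeta_1(\eta,\nu',\nu'',P_\mu x/T)\,\mathcal K^\mu_\Pi(x),
$$
where $\zeta_1\ge0$ is a bump function with small support around $(\eta_0,\nu_0',0,y_0)$.

The finite rank operators $J_\mu P_\mu$ and $(H_\mu+\iota|\mu|^2-E(\eta))\Pi_\mu$ vanish for $\mu\in\fh$. After multiplication by $T$ they are therefore smooth functions of $(\eta,\nu',\nu'',1/T)$, and the first becomes $J'_{\nu'}+O(1/T)$. Apply \eqref{eq:mehler} on the range of $P_\mu$ with $z=1+\ii T\sigma$. For $|x'|\le T$ we obtain
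\begin{equation}\label{eq:Psi}
\Psi^\mu(x)=T^{(1-n')/2}\int\ee^{\ii T\Phi(\sigma,\eta,\nu',y)}\,a_T(\sigma,\eta,\nu',\nu'',y,x')\dd\sigma .
\end{equation}
The amplitudes $a_T$ are uniformly smooth and have small support in all variables except $x'$. They decay rapidly in $x'$, because the range of $\Pi_\mu$ consists of Schwartz functions. For the same reason, $\Psi^\mu(x)$ and all its $\mu$-derivatives are $O(|x'|^{-N})$ when $|x'|>T$.

The kernel of $\ee^{-zH_\mu}\Pi_\mu$ has $L^2$ norm comparable to $1$. By stationary phase in $\sigma$, the $L^2$ norm of $\mathcal K^\mu_\Pi$ in the variable $(1-P_\mu)x$ is thus comparable to $T^{-n'/2}$ on the support of $\zeta_1$. Plancherel's theorem gives
\begin{equation}\label{eq:pair}
\ip{\mathcal K}\Psi=c\iint\zeta_1|\mathcal K^\mu_\Pi(x)|^2\dd x\dd\mu\approx T^{-(m-h)} .
\end{equation}

Next we invert the Fourier transform in \eqref{eq:Psi}. Write $u=u_\fh+u'+u''$ according to $\fk=\fh\oplus\fk_\fa\oplus\fq$. The change of variables from $\mu$ gives a factor $T^{-(m-h)}$, and the phase becomes
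$$
T\big(\Phi+\ip\eta{u_\fh/T}+\ip{\nu'}{u'/T^2}\big)+\ip{\nu''}{u''/T}.
$$
By Step 1, integration in $(\sigma,\eta,\nu')$ gains $T^{-(1+\varrho+m')/2}$, uniformly in $u$. Integration by parts gives in addition rapid decay in $u''/T$ and $u_\fh/T$. It also gains arbitrary powers of $T+|u'|/T$ unless $(y,u'/T^2)$ is close to $w_0$. Let $\mathcal O$ be a given neighbourhood of $w_0$ in $\fp_\fa\times\fk_\fa$. If the supports of $\zeta$ and $\zeta_1$ are small enough, we conclude that
\begin{equation}\label{eq:sup}
|\Psi(x,u)|\lesssim T^{-(m-h)-(n'+m'+\varrho)/2}\Big(1+T\dist\big((x/T,u/T^2),\mathcal O\big)\Big)^{-N}.
\end{equation}

\emph{Step 4: moving the flat.} Repeat the construction with $\fa$ and the base points conjugated by $\exp Y$, where $Y\in\fq$ is small, keeping the same $F_T$. By our hypothesis, the level continues to a level for the conjugated flat. All data depend smoothly on $Y$, and the conditions used above are open. So we obtain functions $\Psi_Y$ which satisfy \eqref{eq:pair} and \eqref{eq:sup} uniformly, with $\Ad(\exp Y)\mathcal O$ in place of $\mathcal O$.

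By Lemma \ref{lem:alg}(4), if $\mathcal O$ is small, the sets belonging to $Y$ and $Y'$ are at distance $\gtrsim|Y-Y'|$. Let $\Psi_*$ be the sum of the $\Psi_Y$ over a $1/T$-separated set of $\approx T^q$ points. Then
$$
\ip{\mathcal K}{\Psi_*}\approx T^{q-(m-h)},\qquad\|\Psi_*\|_\infty\lesssim T^{-(m-h)-(n'+m'+\varrho)/2},\qquad\|\Psi_*\|_1\lesssim T^C .
$$
Compare this with \eqref{eq:Kp} by H\"older's inequality. Letting $T\to\infty$ and then $p\to1$, we find
$$
2s\ge2q+n'+m'+\varrho=d+e(\fa)-h+\varrho .\qedhere
$$
\end{proof}

\subsection{Reduction to one-dimensional flats}

\begin{lem}\label{lem:descent}
We have $e_1\ge e/r$.
\end{lem}

\begin{proof}
Let $\fa$ be a flat of dimension $j\ge2$ with $e(\fa)\ge0$. Let $\fa^1,\dots,\fa^N$ be the distinct hyperplanes of $\fa$ cut out by weights. They are flats with intersection $\{0\}$, so $N\ge j$. Put $a_i=\dim\fp_{\fa^i}-\dim\fp_\fa$, and let $c_i$ be the dimension of the centraliser of $\fa^i$ in $\fq_\fa$.

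A nonzero linear form on $\fa$ vanishes on at most one $\fa^i$. Hence
$$\sum_ia_i=\codim\fp_\fa,\qquad\sum_ic_i\le\dim\fq_\fa ,$$
and some $i$ satisfies $c_i-a_i\le e(\fa)/j$. Since $\fh_{\fa^i}\subset\fh_\fa$, every root plane of $\fq_\fa$ which does not centralise $\fa^i$ lies in $\fq_{\fa^i}$. Therefore
$$
e(\fa^i)\ge e(\fa)-c_i+a_i\ge\frac{j-1}j\,e(\fa).
$$
Iterating, we arrive at a one-dimensional flat with value at least $e(\fa)/j$.
\end{proof}

\subsection{Proof of the lower bounds in Theorems \ref{thm:1} and \ref{thm:2}}
By \cite[Theorem 1.1]{MMN} we have $\thr^*(L)\ge\thr(L)\ge d/2$. This is the bound corresponding to the flat $\{0\}$. For a nonzero flat $\fa$ we combine \eqref{eq:transplant} with Proposition \ref{prop:lower}.

For $\thr^*(L)$ take $\iota=1$, a generic $\eta_0\in\fa$, and the lowest level. This level is a norm on $\fh$, hence convex. So $\nabla^2E$ is positive definite and $\varrho=\dim\fh$. Thus $2\thr^*(L)\ge d+e(\fa)$, and Theorem \ref{thm:1} is proved.

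For $\thr(L)$ we have to take $\iota=0$. Then $E$ is homogeneous of degree one. So $\eta_0$ lies in the kernel of $\nabla^2E(\eta_0)$, while $\ip{\nabla E(\eta_0)}{\eta_0}\ne0$. It follows that
\begin{equation}\label{eq:rank}
\varrho=\operatorname{rank}\nabla^2E(\eta_0)+1 .
\end{equation}

Suppose first that $\dim\fa=1$. By Lemma \ref{lem:alg}(1), every nonzero $\eta\in\fh$ is conjugate under $\exp\fh$ to a nonzero element of $\fa$. Hence $\ker J_\eta=\fp_\fa$, and the lowest level is smooth on $\fh\setminus\{0\}$. Let $\eta_0$ minimise $E(\eta)/|\eta|$. At this point $\nabla^2E$ dominates a positive multiple of the Hessian of $|\eta|$, so $\varrho=\dim\fh$ by \eqref{eq:rank}. This proves $2\thr(L)\ge d+e_1$. The criterion for $\thr(L)=d/2$ now follows from Lemma \ref{lem:descent} and Theorem \ref{thm:1}.

Finally, let $L$ be $\Ad(K)$-invariant and let $\fa$ be any nonzero flat. The maps $J_\eta$, $\eta\in\fa$, commute. So near a generic point of $\fa$ the $b_j$ are linear forms on $\fa$, and they span $\fa^*$. Identify $\fa^*$ with $\fa$. Choose $\eta_0\in\fa$ regular in $\fh$ and such that distinct vectors of the form $\xi=\sum_j(2l_j+1)b_j$ have distinct inner products with $\eta_0$. Choose one such $\xi$ which is regular in $\fh$.

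The function $\ip\xi\cdot$ on $\fa$, extended near $\eta_0$ by invariance under $\exp\fh$, is then a level. Its gradient at $\Ad(k)\eta$, $\eta\in\fa$, is $\Ad(k)\xi$. Its Hessian therefore has rank $\dim\fh-\dim\fa$. By \eqref{eq:rank},
$$
2\thr(L)\ge d+e(\fa)-\dim\fa+1\ge d+e(\fa)-r+1 .
$$
This completes the proof of Theorem \ref{thm:2}.\qed

\section{Applications to particular subgroups}
\label{sec:appl}

Both corollaries rest on the following consequence of Lemma \ref{lem:alg}(1), in which weights are counted with multiplicity:
\begin{equation}\label{eq:count}
e(\fa)\le\#\{\text{roots }\alpha:\alpha|_\fa\ne0\}-\#\{\text{weights }\gamma:\gamma|_\fa\ne0\}.
\end{equation}
Equality holds if $\fa$ contains no coroot, since then $\fh_\fa=\fa$.

\subsection{Proof of Corollary \ref{cor:1}}
Distinct positive roots are not proportional, and nonzero weights occur in opposite pairs. Under the hypothesis, the right-hand side of \eqref{eq:count} is therefore nonpositive, and $e=0$.

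A torus has no roots. In rank one all nonzero linear forms are proportional. For the diagonal subgroup, $\fp$ is the adjoint representation. For $\mathrm{SO}(l)\subset\mathrm{SU}(l)$, the space $\fp_\C$ consists of the traceless symmetric tensors, and its weights include all nonzero weights of $\bigwedge^2\C^l$.\qed

\subsection{Proof of Corollary \ref{cor:2}}
We start with (2). Here $\fp=\R^l$, and the flats are the coordinate subspaces of $\ft$. For a flat of dimension $j$, the space $\fp_\fa$ has codimension $2j$ and its orbit is the whole Grassmannian. Thus
$$e(\fa)=2j(l-2j)-2j.$$
For $l\le3$ this is never positive. For $3\le l\le7$ its maximum $2(l-3)$ is attained at $j=1$, so that $e=e_1$. For larger $l$ it is positive at $j=1$, and $e=l^2/4+O(l)$. All assertions now follow from Theorem \ref{thm:2}.

In (1), the case $l=2$ has the same Lie algebras as the pair $(\mathrm{SO}(6),\mathrm{SO}(5))$, so $e=e_1=4$. Let $l\ge3$. In the standard coordinates $t_1,\dots,t_l$ on $\ft$, the nonzero weights are $\pm t_i\pm t_j$, $i<j$, each with multiplicity one. The roots are these forms together with the $2l$ forms $\pm2t_i$. So \eqref{eq:count} gives $e\le2l$.

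The line $\fa=\{t_1=\dots=t_l\}$ is a flat which contains no coroot, and none of the $t_i$ vanishes on it. Hence $e(\fa)=2l$. We conclude that $e=e_1=2l$ and $\thr(L)=d/2+l$.\qed

\begin{thebibliography}{99}

\bibitem{ACMM} J.~Ahrens, M.~G.~Cowling, A.~Martini and D.~M\"uller, Quaternionic spherical harmonics and a sharp multiplier theorem on quaternionic spheres, \emph{Math. Z.} 294 (2020).

\bibitem{A} G.~Alexopoulos, Spectral multipliers on Lie groups of polynomial growth, \emph{Proc. Amer. Math. Soc.} 120 (1994), 973--979.

\bibitem{C} M.~Christ, $L^p$ bounds for spectral multipliers on nilpotent groups, \emph{Trans. Amer. Math. Soc.} 328 (1991), 73--81.

\bibitem{CW} R.~R.~Coifman and G.~Weiss, \emph{Analyse harmonique non-commutative sur certains espaces homog\`enes}, Lecture Notes in Math. 242, Springer, 1971.

\bibitem{CKS} M.~G.~Cowling, O.~Klima and A.~Sikora, Spectral multipliers for the Kohn sublaplacian on the sphere in $\C^n$, \emph{Trans. Amer. Math. Soc.} 363 (2011), 611--631.

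\bibitem{CS} M.~Cowling and A.~Sikora, A spectral multiplier theorem for a sublaplacian on $\mathrm{SU}(2)$, \emph{Math. Z.} 238 (2001), 1--36.

\bibitem{F} V.~Fischer, Differential structure on the dual of a compact Lie group, \emph{J. Funct. Anal.} 279 (2020).

\bibitem{HY} Z.~Han and Z.~Yang, A sharp spectral multiplier theorem on the Engel group, arXiv:2610.08976.

\bibitem{H} W.~Hebisch, Multiplier theorem on generalized Heisenberg groups, \emph{Colloq. Math.} 65 (1993), 231--239.

\bibitem{HZ} W.~Hebisch and J.~Zienkiewicz, Multiplier theorem on generalized Heisenberg groups II, \emph{Colloq. Math.} 69 (1995), 29--36.

\bibitem{Ho} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

\bibitem{KST} C.~E.~Kenig, R.~J.~Stanton and P.~A.~Tomas, Divergence of eigenfunction expansions, \emph{J. Funct. Anal.} 46 (1982), 28--44.

\bibitem{M12} A.~Martini, Analysis of joint spectral multipliers on Lie groups of polynomial growth, \emph{Ann. Inst. Fourier} 62 (2012), 1215--1263.

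\bibitem{M17} A.~Martini, Joint functional calculi and a sharp multiplier theorem for the Kohn Laplacian on spheres, \emph{Math. Z.} 286 (2017), 1539--1574.

\bibitem{MM14} A.~Martini and D.~M\"uller, Spectral multiplier theorems of Euclidean type on new classes of two-step stratified groups, \emph{Proc. London Math. Soc.} 109 (2014), 1229--1263.

\bibitem{MM16} A.~Martini and D.~M\"uller, Spectral multipliers on $2$-step groups: topological versus homogeneous dimension, \emph{Geom. Funct. Anal.} 26 (2016), 680--702.

\bibitem{MMN} A.~Martini, D.~M\"uller and S.~Nicolussi Golo, Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type, \emph{J. Eur. Math. Soc.} 25 (2023), 785--843.

\bibitem{MaMe} G.~Mauceri and S.~Meda, Vector-valued multipliers on stratified groups, \emph{Rev. Mat. Iberoam.} 6 (1990), 141--154.

\bibitem{Me} R.~Melrose, Propagation for the wave group of a positive subelliptic second-order differential operator, in \emph{Hyperbolic equations and related topics}, Academic Press, 1986, 181--192.

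\bibitem{MS} D.~M\"uller and E.~M.~Stein, On spectral multipliers for Heisenberg and related groups, \emph{J. Math. Pures Appl.} 73 (1994), 413--440.

\bibitem{NSW} A.~Nagel, E.~M.~Stein and S.~Wainger, Balls and metrics defined by vector fields I, \emph{Acta Math.} 155 (1985), 103--147.

\bibitem{N} L.~Niedorf, Spectral multipliers on two-step stratified Lie groups with degenerate group structure, preprint, 2025.

\bibitem{RW} M.~Ruzhansky and J.~Wirth, $L^p$ Fourier multipliers on compact Lie groups, \emph{Math. Z.} 280 (2015), 621--642.

\bibitem{SS} A.~Seeger and C.~D.~Sogge, On the boundedness of functions of (pseudo-)differential operators on compact manifolds, \emph{Duke Math. J.} 59 (1989), 709--736.

\bibitem{SSS} A.~Seeger, C.~D.~Sogge and E.~M.~Stein, Regularity properties of Fourier integral operators, \emph{Ann. of Math.} 134 (1991), 231--251.

\bibitem{VSC} N.~Th.~Varopoulos, L.~Saloff-Coste and T.~Coulhon, \emph{Analysis and geometry on groups}, Cambridge University Press, 1992.

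\end{thebibliography}
\end{document}
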